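\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wid}{\operatorname{width}}

\title{Optimal Sparsification from the Triangle Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the triangle inequality suffices for linear-size sparsification.
Let $f_1,\dots,f_m$ be length functions on a finite abelian group $G$, that is, nonnegative, symmetric and subadditive functions vanishing at the identity.
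Then $\sum_i f_i$ is approximated within a factor $1\pm\eps$, at every point of $G$, by a nonnegative combination of
\[ O(\eps^{-2}\log|G|) \]
of the $f_i$. This is optimal for every such group when $|G|^{-1/20}\le\eps\le 1/20$.
The same upper bound holds for conjugation-invariant length functions on any finite group. For arbitrary length functions on any finite group it holds with an extra factor $\log^2(2/\eps)$.

In particular, sums of monotone subadditive set functions on $k$ elements have sparsifiers of size $O(k/\eps^2)$.
\end{abstract}

\section{Introduction}

Consider a weighted graph on $k$ vertices. In 1996, Bencz\'ur and Karger showed that one can keep $O(\eps^{-2}k\log k)$ of its edges and reweight them so that every cut changes by a factor of at most $1\pm\eps$ \cite{BK96}.
Batson, Spielman and Srivastava later removed the logarithm \cite{BSS12}.

The cut function is a sum with one term for each edge, and the same problem can be posed for any sum $F=\sum_{i=1}^m f_i$ of nonnegative functions on a set $\Omega$.
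An \emph{$\eps$-sparsifier} of $F$ is a vector $w\in\R_{\ge0}^m$ such that
\[ (1-\eps)F(x)\le \sum_i w_if_i(x)\le(1+\eps)F(x)\qquad\text{for all }x\in\Omega . \]
Its \emph{size} is the number of nonzero weights. The theorem on cuts has been extended in two main directions.

\paragraph{Norms and submodular functions.}
Chen, Khanna and Nagda proved the bound $O(\eps^{-2}k\log k)$ for hypergraph cuts \cite{CKN20}.
Jambulapati, Lee, Liu and Sidford proved the bound $O(\eps^{-2}k\log(k/\eps)\log^{2.5}k)$ for sums of seminorms on $\R^k$, and hence for symmetric submodular functions \cite{JLLS23}.
A nearly linear bound also holds for monotone submodular functions \cite{KPS24b}.
Recently, Reis and Rothvoss obtained $O(k/\eps^2)$ for sums of absolute values of linear forms \cite{RR26}.
The general results here rest on convexity.

\paragraph{Codes.}
Khanna, Putterman and Sudan showed that the Hamming weight on a linear code has a sparsifier of size nearly linear in the dimension \cite{KPS24a}.
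For binary codes of dimension $k$, Basu, Kothari, Meka and Tudose recently obtained the optimal size $O(k/\eps^2)$ \cite{BKMT26}.
These results use the algebraic structure of the Hamming weight.

\medskip
In all of these examples the domain is a group, and each term satisfies the triangle inequality. This raises the following question.
\begin{center}
Does the triangle inequality alone force a sum to have a small sparsifier?
\end{center}
We show that on finite groups it does, and with the same size as for graph cuts.

\subsection{Main result}

\subsubsection{Sparsifying sums of length functions}

\begin{definition}[Length functions]
A \emph{length function} on a group $G$ is a map $f:G\to\R_{\ge0}$ with
\[ f(1)=0,\qquad f(x^{-1})=f(x),\qquad f(xy)\le f(x)+f(y). \]
It may vanish at other points than $1$. It is \emph{central} if $f(yxy^{-1})=f(x)$ for all $x,y$.
\end{definition}

Length functions correspond to left-invariant pseudometrics, and central ones to bi-invariant pseudometrics. On an abelian group every length function is central.

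\begin{theorem}[Sparsification theorem]\label{thm:main}
Let $f_1,\dots,f_m$ be length functions on a nontrivial finite group $G$, and let $0<\eps<1$.
\begin{enumerate}
\item If all $f_i$ are central, then $\sum_i f_i$ has an $\eps$-sparsifier of size $O(\eps^{-2}\log|G|)$.
\item In general, $\sum_i f_i$ has an $\eps$-sparsifier of size $O(\eps^{-2}\log^2(2/\eps)\log|G|)$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

The next statement shows that part 1 is optimal for each abelian group, and that part 2 is optimal for each group up to the factor $\log^2(2/\eps)$.

\begin{proposition}[Lower bound]\label{prop:lower}
For every finite group $G$ and every $\eps$ with $|G|^{-1/20}\le\eps\le1/20$, there is a sum of length functions on $G$ all of whose $\eps$-sparsifiers have size $\Omega(\eps^{-2}\log|G|)$.
\end{proposition}

\subsubsection{Set functions and codes}

A set function is \emph{subadditive} if $f(A\cup B)\le f(A)+f(B)$. Monotone subadditive functions are also known as complement-free valuations.

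\begin{corollary}\label{cor:sets}
Let $f_1,\dots,f_m:2^{[k]}\to\R_{\ge0}$ vanish on the empty set. Suppose each is either monotone and subadditive, or symmetric and submodular. Then $\sum_i f_i$ has an $\eps$-sparsifier of size $O(k/\eps^2)$.
\end{corollary}

Monotone subadditive functions need not extend to seminorms.
For example, let $k\ge3$, let $f([k])=2$, and let $f=1$ on all other nonempty sets. A seminorm that equals $1$ on the indicators of $(k-1)$-sets is at most $k/(k-1)$ on the indicator of $[k]$.
In the submodular cases, the corollary removes the logarithmic factors from the bounds quoted above.

\begin{corollary}\label{cor:codes}
Let $A_1,\dots,A_m$ be finite groups with central length functions $|\cdot|_i$, and let $C$ be a nontrivial subgroup of $A_1\times\dots\times A_m$. The weight $c\mapsto\sum_i|c_i|_i$ on $C$ has an $\eps$-sparsifier of size $O(\eps^{-2}\log|C|)$.
\end{corollary}

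This covers the Lee metric, the sum-rank metric, and the Hamming metric on non-abelian group codes.

\subsection{High-level ideas of the proof of Theorem~\ref{thm:main}}

Write $f=(f_1,\dots,f_m)$. We repeatedly reweight the terms so that a constant fraction of them disappear.
Suppose this is impossible with error $\eps$. Then linear programming duality produces a large set of coordinates with the following property.
For a random sign vector $s$ there is a measure $\nu_s$ on $G$ such that, on those coordinates, $\int f\,d\nu_s$ has entries in $[0,1]$ and expected inner product $\Omega(\eps m)$ with $s$.

As a toy case, suppose each $\nu_s$ is a unit mass at one point $x_s$. Then $x_s$ carries $\Omega(\eps^2m)$ bits of information about $s$, and so $m=O(\eps^{-2}\log|G|)$.
In general $\nu_s$ is spread over many points, and $\int f_i\,d\nu_s$ may come from rare points at which $f_i$ is very large. One sample from $\nu_s$ then says little about $s$.

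We therefore multiply many samples together, which gives a random walk on $G$. By the triangle inequality, a jump of size $h$ in coordinate $i$ usually stays visible in the product for a time of order $h$.
We cut $f_i$ into dyadic layers and observe the layer at height $h$ on that time scale. Two further ideas prevent logarithmic losses.
\begin{enumerate}
\item We multiply the walks for different heights into one group element. The information used at all heights then adds up to $O(\log|G|)$, by a telescoping sum of entropies.
\item The integral of a layer is the derivative at time zero of its mean along the walk. We expand this derivative in third-order finite differences. They can be estimated from three walks with so little variance that the expansion converges geometrically.
\end{enumerate}
Third-order differences require deleting a letter from the middle of a word. This is the only place where centrality is used. Without it we use second-order differences, at a cost depending only on $\eps$.

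\subsection{Related work}

Sampling terms according to their importance applies to any sum \cite{RY22,KZ23}. It gives size $O(\eps^{-2}S\log|\Omega|)$, where $S=\sum_i\max_x f_i(x)/F(x)$.
On $\F_2^k$ the quantity $S$ can be as large as $k$, so this bound is at best quadratic in the worst case.

Brakensiek and Guruswami characterized the sparsifiability of $\{0,1\}$-valued functions up to polylogarithmic factors \cite{BG25}, and Lovett, Meka and Wang sharpened their bound \cite{LMW26}.
The proof in \cite{BG25} uses Gilmer's entropy method \cite{Gil22}, which also combines independent samples into one object of bounded entropy.
Khanna, Putterman and Sudan have developed a theory for real-valued functions; see the account in \cite[Section 6.1]{BPSV26}. We have not determined what bound that theory yields for length functions.
We know of no earlier linear-size bound for general length functions, or for monotone subadditive set functions.

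\paragraph{Comparison with the recent linear-size results.}
The closest results are those of \cite{RR26,BKMT26}.
We follow \cite{RR20,RR26} in building a sparsifier by repeated partial coloring.
The partial coloring in \cite{RR26} comes from a volume estimate, which uses Minkowski subtraction in $\R^k$. That operation is not available here.
We instead optimize a random linear objective, as Eldan and Singh do \cite{ES18}, and apply the Sauer--Shelah lemma in the manner of Elton \cite{Elt83}.
Our theorem concerns finite groups, so it does not contain the results on $\R^k$. Our construction is also not efficient, unlike several of those above.

Bounding a correlation by mutual information is standard \cite{RZ16}, and so are entropy increments of random walks \cite{KV83}. Our expansion of a derivative is a form of Richardson extrapolation.

\subsection{Organization}

Section~\ref{sec:prelim} collects basic facts. Section~\ref{sec:width} reduces sparsification to a bound on a mean width.
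Section~\ref{sec:diff} proves moment bounds for finite differences along random walks.
Section~\ref{sec:proof} proves the main theorem and its corollaries, and Section~\ref{sec:conclusion} lists open problems. The lower bounds are in Appendix~\ref{app:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms and entropies are natural, and $n:=\log|G|$. We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$.
The norm $\|\cdot\|$ is Euclidean. All measures are finite and nonnegative.

\begin{lemma}[Deleting a letter]\label{lem:delete}
Let $f$ be a length function and let $x,y,z\in G$. If $x=1$, or $z=1$, or $f$ is central, then $|f(xyz)-f(xz)|\le f(y)$.
\end{lemma}

\begin{proof}
The first two cases follow from the triangle inequality and symmetry. For the third, apply the first case to $xyz=(xyx^{-1})\,xz$.
\end{proof}

\subsection{Mutual information}

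We use the data processing inequality and the following standard fact. If $U,U'$ are conditionally independent given $X$, then
\begin{equation}\label{eq:subadd}
I(X;U,U')\le I(X;U)+I(X;U').
\end{equation}

\begin{lemma}\label{lem:info}
Let $s$ be uniform in $\{\pm1\}^m$, let $Z$ be a random variable with finitely many values, and let $R=R(Z)\in\R^m$. Then
\[ |\E\ip{s}{R}|\le\sqrt{2\,I(s;Z)\,\E\|R\|^2}. \]
\end{lemma}

\begin{proof}
Put $b=\E[s\mid Z]$. Pinsker's inequality gives $\E b_i^2\le2I(s_i;Z)$. The $s_i$ are independent, so $\sum_iI(s_i;Z)\le I(s;Z)$.
Now apply Cauchy--Schwarz to $\E\ip{s}{R}=\E\ip{b}{R}$.
\end{proof}

\subsection{Poisson products}

For a measure $\lambda$ on $G$, the \emph{Poisson product} with intensity $\lambda$ is $P(\lambda)=\xi_1\cdots\xi_N$.
Here $N$ is Poisson with mean $\lambda(G)$, the $\xi_j$ have law $\lambda/\lambda(G)$, and all are independent. We put $P(0)=1$.
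The product of independent copies of $P(t\nu)$ and $P(t'\nu)$ has the law of $P((t+t')\nu)$.
If $u(1)=0$, then $g(t)=\E u(P(t\nu))$ is smooth, with $g(0)=0$ and $g'(0)=\int u\,d\nu$.

\begin{lemma}\label{lem:tail}
Let $f$ be a length function, and let $W$ be a product of independent Poisson products whose intensities sum to $\lambda$. Then $\E f(W)\le\int f\,d\lambda$. If $\int f\,d\lambda\le h/8$, then
\[ \Pr[f(W)>h/4]\le \frac{64}{h^2}\int\min(f,h)^2\,d\lambda . \]
\end{lemma}

\begin{proof}
We have $f(W)\le\sum_\xi f(\xi)$, where the sum is over all factors. This gives the first claim.
If $f(W)>h/4$, then $T=\sum_\xi\min(f(\xi),h)$ also exceeds $h/4$. The variable $T$ has mean at most $h/8$ and variance $\int\min(f,h)^2d\lambda$. Chebyshev's inequality gives the second claim.
\end{proof}

\section{From width to sparsifiers}\label{sec:width}

In this section $\Omega$ is any finite set, $f=(f_1,\dots,f_m):\Omega\to\R_{\ge0}^m$ is any map, and $F=\sum_if_i$.

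\begin{definition}[Width]
Let $K(f)$ be the polytope consisting of those vectors $\int f\,d\nu$ that lie in $[0,1]^m$, where $\nu$ ranges over measures on $\Omega$. For uniform $s\in\{\pm1\}^m$, put
\[ \wid(f)=\E_s\max_{v\in K(f)}\ip{s}{v}. \]
\end{definition}

For $I\subseteq[m]$ we write $f_I=(f_i)_{i\in I}$. The definition of $K(f_I)$ places no bound on the coordinates outside $I$.

\begin{lemma}[Partial coloring]\label{lem:coloring}
Let $\delta>0$, and suppose $\wid(f_I)\le\delta|I|$ whenever $|I|\ge m/4$. Then there is $y\in[-1,1]^m$ with at least $m/200$ coordinates equal to $-1$ such that
\[ |\ip{y}{f(x)}|\le300\,\delta F(x)\qquad\text{for all }x\in\Omega . \]
\end{lemma}

\begin{proof}
Put $\eta=300\delta$. Let $Q$ be the set of $y\in[-1,1]^m$ with $|\ip{y}{f(x)}|\le\eta F(x)$ for all $x$.
Since $Q=-Q$, it suffices to find a point of $Q$ with at least $m/100$ coordinates in $\{\pm1\}$. Suppose there is none.

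Given $s\in\{\pm1\}^m$, let $y$ maximize $\ip{s}{y}$ over $Q$. Linear programming duality gives $z\in\R^m$ and nonnegative combinations $v,v'$ of the vectors $f(x)$ such that
\[ s=v-v'+z,\qquad \eta\,(\|v\|_1+\|v'\|_1)+\|z\|_1=\ip{s}{y}\le m . \]
By complementary slackness, $z_i\ne0$ only if $|y_i|=1$. Also, at most $m/100$ coordinates have $v_i+v_i'>100/\eta$. So there is a set $S(s)$ of size at most $m/50$ such that
\begin{equation}\label{eq:flat}
s_i=v_i-v_i'\quad\text{and}\quad 0\le v_i,v_i'\le100/\eta\qquad\text{for all }i\notin S(s).
\end{equation}

Let $H_2$ denote binary entropy in bits. There are at most $2^{H_2(1/50)m}\le2^{0.15m}$ possible sets $S(s)$. Hence one set $S$ occurs for at least $2^{0.85m}$ sign vectors.
These vectors have at least $2^{0.83m}$ distinct restrictions to $[m]\setminus S$.
Since $\sum_{j\le m/4}\binom mj\le2^{H_2(1/4)m}\le2^{0.82m}$, the Sauer--Shelah lemma gives a set $I\subseteq[m]\setminus S$ with $|I|>m/4$ on which they realize every sign pattern.

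By \eqref{eq:flat}, for each $\sigma\in\{\pm1\}^I$ there are $p,p'\in K(f_I)$ with $p-p'=(\eta/100)\sigma=3\delta\sigma$. Therefore
\[ 3\delta|I|=\ip{\sigma}{p}+\ip{-\sigma}{p'} . \]
Averaging over $\sigma$ gives $3\delta|I|\le2\wid(f_I)\le2\delta|I|$, a contradiction.
\end{proof}

It remains to prove the following estimate.

\begin{theorem}[Width theorem]\label{thm:width}
If $f_1,\dots,f_m$ are length functions on $G$, then
\[ \wid(f)\lesssim\sqrt{nm}\,\log(2+m/n). \]
If they are all central, then $\wid(f)\lesssim\sqrt{nm}$.
\end{theorem}

\section{Finite differences along random walks}\label{sec:diff}

Fix length functions $f_1,\dots,f_m$ on $G$. For each $s\in\{\pm1\}^m$, fix a measure $\nu_s$ attaining the maximum in the definition of the width. Thus
\begin{equation}\label{eq:nu}
\int f_i\,d\nu_s\le1\ \text{ for all }i,s,\qquad \wid(f)=\E_s\Big\langle s,\int f\,d\nu_s\Big\rangle .
\end{equation}

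\subsection{Layers and walks}

A \emph{height} is a number $h=2^j$ with $j\in\Z$. The \emph{layer} of $f_i$ at height $h$ is
\[ u_{i,h}=\min\big(\max(f_i-h,0),\,h\big),\qquad u_h=(u_{1,h},\dots,u_{m,h}). \]
It is a $1$-Lipschitz function of $f_i$ with values in $[0,h]$, and it vanishes where $f_i\le h$. We have $\sum_hu_{i,h}=f_i$. Define
\[ \mu_{i,h}=\frac1h\,\E_s\int\min(f_i,h)^2\,d\nu_s,\qquad M_h=\sum_i\mu_{i,h}. \]
For $a\ge0$ we have $\sum_h\min(a,h)^2/h=\sum_{h\le a}h+\sum_{h>a}a^2/h\le4a$. So \eqref{eq:nu} gives
\begin{equation}\label{eq:mass}
\sum_hM_h\le4m .
\end{equation}

\begin{definition}[Walks]
Random elements $W_1,\dots,W_r$ of $G$ form a \emph{system of walks} with \emph{durations} $\tau_1,\dots,\tau_r$ if there is a finite collection of random sign vectors, each uniform in $\{\pm1\}^m$, such that the following holds conditionally on them.
The $W_a$ are independent, and $W_a$ is a product of independent Poisson products $P(t\nu_s)$. Here each $s$ is a specified member of the collection, and the numbers $t$ are deterministic with sum $\tau_a$.
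\end{definition}

\begin{lemma}[Moment bound]\label{lem:moment}
Fix $i$ and $h$. Let $0<\theta\le1/32$, $0<\rho\le1$, $1\le\ell\le3$ and $\ell\le r\le4$.
Let $W_1,\dots,W_r$ be a system of walks with all durations at most $4\theta h$ and with $\tau_1\le4\rho\theta h$.
Suppose a real random variable $D$ satisfies
\[ |D|\le4\min\{h,f_i(W_1),\dots,f_i(W_\ell)\}, \]
and vanishes whenever $f_i(W_a)\le h/4$ for all $a\in[r]$. Then
\[ \E D^2\lesssim\rho\,\theta^\ell h^2\mu_{i,h}. \]
If $\ell=r=2$, then also $\E|D|\lesssim\theta^2h\,\mu_{i,h}$.
\end{lemma}

\begin{proof}
Let $\chi_a$ be the indicator of the event $f_i(W_a)>h/4$. Condition on the sign vectors.
By \eqref{eq:nu} and Lemma~\ref{lem:tail}, the conditional mean of $f_i(W_b)$ is at most $\tau_b\le h/8$.
The same lemma bounds the conditional mean of $\chi_a$ by a quantity whose expectation is $64\mu_{i,h}\tau_a/h$.
By conditional independence, for every $B\subseteq[r]\setminus\{a\}$,
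\begin{equation}\label{eq:product}
\E\Big[\chi_a\prod_{b\in B}\frac{f_i(W_b)}h\Big]\le64\,\mu_{i,h}\prod_{b\in B\cup\{a\}}\frac{\tau_b}h .
\end{equation}

For each $a\in[r]$, choose $B_a\subseteq[\ell]\setminus\{a\}$ of size $\min(2,|[\ell]\setminus\{a\}|)$, containing $1$ if $a\ne1$.
Then $B_a\cup\{a\}$ contains $1$ and has at least $\ell$ elements. Since $|B_a|\le2$, the hypotheses give
\[ D^2\le16h^2\sum_{a=1}^r\chi_a\prod_{b\in B_a}\frac{f_i(W_b)}h . \]
The first claim now follows from \eqref{eq:product}. For the second, apply \eqref{eq:product} to the bound $|D|\le4\chi_1f_i(W_2)+4\chi_2f_i(W_1)$.
\end{proof}

\subsection{Mixed differences}

Call an order $\ell$ \emph{admissible} if $\ell\in\{1,2\}$, or if $\ell=3$ and all $f_i$ are central.
For $x\in G^\ell$ and $S\subseteq[\ell]$, let $x_S$ be the product of the $x_a$ with $a\in S$, in increasing order of $a$. Define
\[ D_h(x)=\sum_{S\subseteq[\ell]}(-1)^{\ell-|S|}\,u_h(x_S)\in\R^m . \]
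We give $G^\ell$ the group law
\[ x*y=(y_1x_1,\ x_2y_2,\ \dots,\ x_\ell y_\ell). \]
The order in the first coordinate is reversed so that, for $\ell\le2$, the letters of $y$ appear at the ends of each word.

\begin{lemma}\label{lem:diff}
Let $\ell$ be admissible, $0<\theta\le1/32$ and $0<\rho\le1$. Let $X_1,\dots,X_\ell,Y_1,\dots,Y_\ell$ be a system of walks.
Suppose the $X_a$ have durations at most $2\theta h$ and the $Y_a$ have durations at most $2\rho\theta h$. Then
\[ \E\|D_h(X)\|^2\lesssim\theta^\ell h^2M_h,\qquad \E\|D_h(X*Y)-D_h(X)\|^2\lesssim\rho\,\theta^\ell h^2M_h . \]
If $\ell=2$, then also $\E\|D_h(X)\|_1\lesssim\theta^2hM_h$.
\end{lemma}

\begin{proof}
Fix a coordinate $i$. Consider a word with at most four letters, of which $\ell$ are marked. Assume that each marked letter is the first or last letter, or that $f_i$ is central.
Let $D$ be the alternating sum of $u_{i,h}$ over the $2^\ell$ words obtained by deleting subsets of the marked letters.
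For a marked letter $w$, pair the words that differ only by the deletion of $w$. Lemma~\ref{lem:delete} gives
\[ |D|\le2^{\ell-1}\min(h,f_i(w)). \]
If $f_i\le h/4$ on every letter, then $f_i\le h$ on all these words, and $D=0$.
So $D$ satisfies the pointwise hypotheses of Lemma~\ref{lem:moment}, with the marked letters as $W_1,\dots,W_\ell$.

Apply this to the word $X_1\cdots X_\ell$ with all letters marked, and sum over $i$. This gives the first and third claims.

For the second claim, pass from $X$ to $X*Y$ one entry at a time. Consider the step that changes entry $a$, and let $V_b$ be the current value of entry $b\ne a$. The duration of $V_b$ is at most $4\theta h$.
The change in $D_h$ at this step is the alternating sum associated with the word
\[ Y_1X_1V_2\cdots V_\ell\quad(a=1),\qquad V_1\cdots V_{a-1}X_aY_aV_{a+1}\cdots V_\ell\quad(a\ge2), \]
in which all letters except $X_a$ are marked. When $\ell\le2$, the marked letters are at the ends.
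Apply Lemma~\ref{lem:moment} with $W_1=Y_a$ and sum over $i$. There are at most three steps, so the claim follows.
\end{proof}

\section{Proof of the sparsification theorem}\label{sec:proof}

Fix a positive integer $J$ and let $\mathcal H=\{2^j:|j|\le J\}$. None of our bounds will depend on $J$. Put
\[ g_{h,s}(t)=\E\,u_h(P(t\nu_s))\in\R^m,\qquad (\Delta_tg)(t')=g(t'+t)-g(t'). \]

\subsection{Controlling all heights at once}

\begin{proposition}\label{prop:key}
Let $\ell$ be admissible, let $0<\theta\le1/32$, and let $c_1,\dots,c_\ell\in\{1,2\}$. Then
\[ \Big|\sum_{h\in\mathcal H}\frac1h\,\E_s\big\langle s,\ \Delta_{c_1\theta h}\cdots\Delta_{c_\ell\theta h}\,g_{h,s}(0)\big\rangle\Big|\lesssim\sqrt{\theta^\ell nm}. \]
\end{proposition}

\begin{proof}
Independently for each $j$ with $|j|\le J$, choose a uniform sign vector $s^j$ and then an element $X^j\in G^\ell$.
Given $s^j$, the entries of $X^j$ are independent, and entry $a$ has the law of $P(c_a\theta2^j\nu_{s^j})$. Put $R_j=2^{-j}D_{2^j}$.
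Durations add when Poisson products are multiplied, so the sum to be bounded equals
\[ \sum_j\E\ip{s^j}{R_j(X^j)} . \]

\emph{The entropy budget.}
For an integer $k\ge1$, define $Z_{j,k}\in G^\ell$ by
\[ Z_{j,k}=1\quad(j<-J),\qquad Z_{j,k}=X^j*Z_{j-k,k}\quad(|j|\le J). \]
The elements $X^j$ and $Z_{j-k,k}$ are independent, and $*$ is a group law. Hence
\[ \iota_{j,k}:=I(X^j;Z_{j,k})=H(Z_{j,k})-H(Z_{j-k,k}). \]
These differences telescope along each residue class of $j$ modulo $k$. Therefore
\begin{equation}\label{eq:budget}
\sum_j\iota_{j,k}\le k\log|G^\ell|\le3kn .
\end{equation}

\emph{Approximations of one height.}
Fix $j$ and put $h=2^j$. For $k\ge1$, let $Y^k$ have the law of $Z_{j-k,k}$. Take the $Y^k$ independent of each other and of $(s^j,X^j)$. Put $U_k=X^j*Y^k$.
For $k>2J$ we have $U_k=X^j$, so
\begin{equation}\label{eq:chain}
R_j(X^j)=R_j(U_1)+\sum_{k\ge1}\big(R_j(U_{k+1})-R_j(U_k)\big),
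\end{equation}
and the sum is finite. Data processing and \eqref{eq:subadd} give
\[ I(s^j;U_k,U_{k+1})\le I(X^j;U_k,U_{k+1})\le\iota_{j,k}+\iota_{j,k+1}. \]

The entries of $X^j$ and $Y^k$ form a system of walks. Those of $Y^k$ have durations at most
\[ 2\theta h\sum_{q\ge1}2^{-qk}\le2\theta h\cdot2^{1-k}. \]
Lemma~\ref{lem:diff} with $\rho=2^{1-k}$, followed by the triangle inequality, shows that
\[ \E\|R_j(U_1)\|^2\lesssim\theta^\ell M_h,\qquad \E\|R_j(U_{k+1})-R_j(U_k)\|^2\lesssim2^{-k}\theta^\ell M_h . \]
Applying Lemma~\ref{lem:info} to each term of \eqref{eq:chain}, we obtain
\[ |\E\ip{s^j}{R_j(X^j)}|\lesssim\sum_{k\ge1}\sqrt{2^{-k}\,\theta^\ell M_{2^j}\,(\iota_{j,k}+\iota_{j,k+1})}. \]

\emph{Summing over heights.}
For each $k$, sum over $j$ using Cauchy--Schwarz, \eqref{eq:mass} and \eqref{eq:budget}. The total is
\[ \lesssim\sqrt{\theta^\ell nm}\ \sum_{k\ge1}\sqrt{k2^{-k}}\lesssim\sqrt{\theta^\ell nm}.\qedhere \]
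\end{proof}

\subsection{Proof of Theorem~\ref{thm:width}}

We have $g_{h,s}'(0)=\int u_h\,d\nu_s$ and $\sum_hu_h=f$. By \eqref{eq:nu}, the width is the limit as $J\to\infty$ of
\[ \Sigma_J=\sum_{h\in\mathcal H}\E_s\ip{s}{g'_{h,s}(0)} . \]
Write $g=g_{h,s}$ and $T=h/32$. In the sums below, $t=\theta h$ and $\theta$ ranges over $2^{-6},2^{-7},\dots$.

\paragraph{Case 1: all $f_i$ are central.}
Put $A(t)=(4g(t)-g(2t))/(2t)$. Since $g(0)=0$, we have $A(t)\to g'(0)$ as $t\to0$, and
\[ A(t)-A(2t)=\frac{g(4t)-6g(2t)+8g(t)}{4t}=\frac{\Delta_t^2\Delta_{2t}\,g(0)+2\Delta_t^3\,g(0)}{4t}. \]
Telescoping gives
\[ g'(0)=\frac{4\Delta_Tg(0)-\Delta_{2T}g(0)}{2T}+\sum_\theta\frac{\Delta_t^2\Delta_{2t}\,g(0)+2\Delta_t^3\,g(0)}{4\theta h}. \]
Apply Proposition~\ref{prop:key} with $\ell=1$ to the first term, and with $\ell=3$ to each term of the sum. This yields
\[ |\Sigma_J|\lesssim\sqrt{nm}\,\Big(1+\sum_\theta\theta^{-1}\theta^{3/2}\Big)\lesssim\sqrt{nm}. \]

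\paragraph{Case 2: general length functions.}
Telescoping $g(t)/t$ gives
\[ g'(0)=\frac{\Delta_Tg(0)}T-\sum_\theta\frac{\Delta_t^2g(0)}{2\theta h}. \]
By Proposition~\ref{prop:key} with $\ell=1$, the first term contributes $O(\sqrt{nm})$ to $\Sigma_J$. By the case $\ell=2$, so does each $\theta$.
The last claim of Lemma~\ref{lem:diff}, together with \eqref{eq:mass}, shows that the contribution of $\theta$ is also $O(\theta m)$. Hence
\[ |\Sigma_J|\lesssim\sqrt{nm}+\sum_\theta\min(\sqrt{nm},\theta m)\lesssim\sqrt{nm}\,\log(2+m/n). \]
Letting $J\to\infty$ completes the proof in both cases. \qed

\subsection{Proof of Theorem~\ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eta(r)=\sqrt{n/r}$ in the central case, and $\eta(r)=\sqrt{n/r}\,\log(2+r/n)$ in general.
Nonnegative multiples of length functions are length functions, and they remain central if they were.

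Suppose the current sum has $r$ nonzero terms. By Theorem~\ref{thm:width}, applied to subfamilies, the hypothesis of Lemma~\ref{lem:coloring} holds with $\delta=O(\eta(r))$.
Take $y$ from that lemma and multiply term $i$ by $1+y_i$. At most $199r/200$ terms remain, and at every point the sum changes by a factor $1\pm O(\eta(r))$.

Repeat this until at most $N$ terms remain, where $N\ge n$ is chosen below. For $r\ge N$ we have $\eta(r)\lesssim(N/r)^{1/4}\eta(N)$.
The successive values of $r$ decrease geometrically, so the relative errors sum to $O(\eta(N))$.
Take $N=Cn\eps^{-2}$ in the central case and $N=Cn\eps^{-2}\log^2(2/\eps)$ in general. For a large absolute constant $C$, the errors sum to at most $\eps/2$.
The final sum then lies between $(1-\eps/2)F$ and $e^{\eps/2}F\le(1+\eps)F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
Regard $2^{[k]}$ as the group $\F_2^k$ under symmetric difference. Every element is its own inverse, so it suffices to check the triangle inequality.
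If $f$ is monotone and subadditive, then $f(A\triangle B)\le f(A\cup B)\le f(A)+f(B)$.
If $f$ is symmetric and submodular with $f(\emptyset)=0$, then
\begin{align*}
f(A\triangle B)&\le f(A\setminus B)+f(B\setminus A)=f(A\cap B^c)+f(A\cup B^c)\\
&\le f(A)+f(B^c)=f(A)+f(B).
\end{align*}
Now apply part 1 of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
Each map $c\mapsto|c_i|_i$ is a central length function on $C$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:conclusion}

We have determined, up to a constant factor, the worst-case size of sparsifiers for sums of length functions on each finite abelian group, for $\eps$ in the range of Proposition~\ref{prop:lower}.
For fixed small $\eps$, the answer is $\Theta(\log|G|)$ on every sufficiently large finite group.

For length functions that are not central, our bounds differ by the factor $\log^2(2/\eps)$. We do not know whether this factor is necessary.

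The proof uses linear programs with $2|G|$ constraints. It would be interesting to know for which succinctly given length functions a sparsifier of optimal size can be found in time polynomial in $m$ and $\log|G|$.

Finally, finiteness of $G$ enters the estimates only through the entropy budget \eqref{eq:budget}. It is natural to ask which notion of dimension should replace $\log|G|$ for infinite groups.

\begin{thebibliography}{BKMT26}

\bibitem[BG25]{BG25}
J.~Brakensiek and V.~Guruswami. Redundancy is all you need. In \emph{STOC}, 2025.

\bibitem[BK96]{BK96}
A.~Bencz\'ur and D.~Karger. Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. In \emph{STOC}, 1996.

\bibitem[BKMT26]{BKMT26}
A.~Basu, P.~K. Kothari, R.~Meka, and S.~Tudose. Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261, 2026.

\bibitem[BPSV26]{BPSV26}
J.~Brakensiek, A.~Putterman, A.~Sharma, and S.~Velusamy. Cores characterize the one-pass streaming complexity of CSPs. arXiv:2610.07455, 2026.

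\bibitem[BSS12]{BSS12}
J.~Batson, D.~Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 41(6), 2012.

\bibitem[CKN20]{CKN20}
Y.~Chen, S.~Khanna, and A.~Nagda. Near-linear size hypergraph cut sparsifiers. In \emph{FOCS}, 2020.

\bibitem[Elt83]{Elt83}
J.~Elton. Sign-embeddings of $\ell_1^n$. \emph{Trans. Amer. Math. Soc.}, 279, 1983.

\bibitem[ES18]{ES18}
R.~Eldan and M.~Singh. Efficient algorithms for discrepancy minimization in convex sets. \emph{Random Structures Algorithms}, 53(2), 2018.

\bibitem[Gil22]{Gil22}
J.~Gilmer. A constant lower bound for the union-closed sets conjecture. arXiv:2211.09055, 2022.

\bibitem[JLLS23]{JLLS23}
A.~Jambulapati, J.~R. Lee, Y.~P. Liu, and A.~Sidford. Sparsifying sums of norms. In \emph{FOCS}, 2023.

\bibitem[KPS24a]{KPS24a}
S.~Khanna, A.~Putterman, and M.~Sudan. Code sparsification and its applications. In \emph{SODA}, 2024.

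\bibitem[KPS24b]{KPS24b}
S.~Khanna, A.~Putterman, and M.~Sudan. Almost-tight bounds on preserving cuts in classes of submodular hypergraphs. In \emph{ICALP}, 2024.

\bibitem[KV83]{KV83}
V.~Kaimanovich and A.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11(3), 1983.

\bibitem[KZ23]{KZ23}
J.~Kudla and S.~\v{Z}ivn\'y. Sparsification of monotone $k$-submodular functions of low curvature. arXiv:2302.03143, 2023.

\bibitem[LMW26]{LMW26}
S.~Lovett, R.~Meka, and Y.~Wang. Moonflowers and efficient code sparsification. arXiv:2605.08676, 2026.

\bibitem[RR20]{RR20}
V.~Reis and T.~Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. In \emph{SODA}, 2020.

\bibitem[RR26]{RR26}
V.~Reis and T.~Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147, 2026.

\bibitem[RY22]{RY22}
A.~Rafiey and Y.~Yoshida. Sparsification of decomposable submodular functions. arXiv:2201.07289, 2022.

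\bibitem[RZ16]{RZ16}
D.~Russo and J.~Zou. Controlling bias in adaptive data analysis using information theory. In \emph{AISTATS}, 2016.

\end{thebibliography}

\appendix

\section{Lower bounds}\label{app:lower}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $k=\lfloor\frac12\log_2|G|\rfloor$, and let $r$ be the largest power of two with $r\le1/(200\eps^2)$.
Let $\mathcal A$ be a list of $r^4$ vectors in $\{\pm1\}^r$ such that a uniform member has unbiased, $4$-wise independent coordinates.
One obtains such a list by applying a nontrivial additive character to the values of the polynomials of degree at most $3$ over $\F_r$.

The hypothesis on $\eps$ gives $2^kr^4\le(|G|-1)/2$. So we can choose elements $x_{\sigma,a}\ne1$, for $\sigma\in\{\pm1\}^k$ and $a\in\mathcal A$, such that the sets $\{x_{\sigma,a},x_{\sigma,a}^{-1}\}$ are disjoint.
For $b\in[k]$ and $i\in[r]$, define
\[ f_{b,i}(x_{\sigma,a}^{\pm1})=\frac{3+\sigma_ba_i}2 . \]
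Put $f_{b,i}(1)=0$, and $f_{b,i}=1$ at all remaining points. These $m=kr$ functions are symmetric and take values in $[1,2]$ away from the identity, so they are length functions.

Let $w$ be an $\eps$-sparsifier of their sum, and put $y_b=(w_{b,i}-1)_{i\in[r]}$. The error at each point is at most $2\eps m$.
Subtracting the errors at $x_{\sigma,a}$ and $x_{-\sigma,a}$, and maximizing over $\sigma$, gives
\[ \sum_b|\ip{a}{y_b}|\le4\eps m\qquad\text{for all }a\in\mathcal A . \]
We have $\E_a\ip{a}{y}^2=\|y\|^2$ and $\E_a\ip{a}{y}^4\le3\|y\|^4$. By H\"older's inequality, $\E_a|\ip{a}{y}|\ge\|y\|/\sqrt3$.
If $z_b$ of the weights in block $b$ are zero, then $\|y_b\|\ge\sqrt{z_b}\ge z_b/\sqrt r$. Hence
\[ \sum_bz_b\le4\sqrt{3r}\,\eps m<m/2 . \]
So $w$ has size at least $kr/2=\Omega(\eps^{-2}\log|G|)$.
\end{proof}

Symmetry cannot be dropped from Theorem~\ref{thm:main}, as the following version of the standard example of directed cuts shows.

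\begin{proposition}
For every $k\ge2$, there is a sum of $k^2$ nonnegative subadditive functions on an abelian group $G$ with $\log|G|=O(k\log k)$, all vanishing at the identity, such that every $\frac12$-sparsifier keeps all the terms.
\end{proposition}

\begin{proof}
Let $N=10k^2$ and $G=(\Z/N)^k\times(\Z/N)^k$. Let $f_{ij}(x,y)$ be the least nonnegative residue of $x_i-y_j$. These functions are subadditive.
Evaluating at $(\mathbf 1,0)$ shows that any $\frac12$-sparsifier $w$ has $\sum w_{ij}\le2k^2$.
At $(\mathbf 1-e_i,e_j)$, the function $f_{ij}$ equals $N-1$ and all the others are at most $1$.
If $w_{ij}=0$, the weighted sum at this point is at most $2k^2<(N-1)/2$, a contradiction.
\end{proof}

\end{document}
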